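\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\EE{\mathbb E}
\newcommand\sA{\mathcal A}
\newcommand\sE{\mathcal E}
\newcommand\sH{\mathcal H}
\newcommand\sK{\mathcal K}
\newcommand\sN{\mathcal N}
\newcommand\Ga{\Gamma}
\newcommand\de{\delta}
\newcommand\ka{\kappa}
\newcommand\om{\omega}
\newcommand\oo{\infty}
\newcommand\id{\mathbf 1}
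\newcommand\supp{\operatorname{supp}}

\title[Weighted self-avoiding walks and locality]
{Weighted self-avoiding walks and locality\\ without height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Self-avoiding walk, connective constant, bridge constant, locality,
Hammersley--Welsh bound, transitive graph, Cayley graph}
\subjclass[2020]{05C30, 20F65, 82B41}

\begin{document}

\begin{abstract}
We prove that the number of $n$-step self-avoiding walks on an infinite
transitive graph is at most $e^{C\sqrt n}\mu^n$, where $\mu$ is the connective
constant and $C$ depends on the degree alone. The bound extends to summable
long-range weights, and no height function is assumed.

There are two main consequences. The connective constant is continuous under
local convergence of infinite transitive graphs, as conjectured by Benjamini.
On every infinite, finitely generated group, the weighted connective constant is
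continuous in the weight function for the $L^1$ norm. We show also that, on
virtually indicable groups, the weighted connective and bridge constants agree
without the H\"older condition of Grimmett and Li.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $c_n$ be the number, or the total weight, of the $n$-step self-avoiding walks
(SAWs) from a vertex of a transitive graph. The \emph{connective constant}
$\mu=\inf_n c_n^{1/n}$ is bounded above by any single $c_n^{1/n}$. In order to
prove that $\mu$ depends continuously on the graph or on the weights, one needs
a matching lower bound, and thus a way of assembling long SAWs from short ones.
The usual way, due to Hammersley and Welsh \cite{HW}, is to stack \lq bridges',
and it requires a height function. This paper gives a lower bound that is valid,
uniformly, for all infinite transitive graphs.

Our starting point is the main theorem of Grimmett and Li \cite{GL}. It concerns
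a finitely generated, virtually indicable group, carrying a weight function
$\phi$, a length function $\ell$, and a height function $h$, and it assumes that
\begin{equation}\label{eq:holder}
|h(u)-h(v)|\le C\,\ell(u^{-1}v)^\epsilon\qquad\text{whenever }\phi(u^{-1}v)>0,
\end{equation}
for some $\epsilon\in[1,2)$. The conclusions are that the connective constant
equals the bridge constant, and that it is continuous for a distance which
measures the uniform \emph{relative} change in $\phi$ and $\ell$. We remove
\eqref{eq:holder} from both conclusions. In the second, we also remove virtual
indicability and allow a much weaker mode of convergence. The following is a
short form of Theorems \ref{thm:bridge} and \ref{thm:cont}.

\begin{theorem}\label{thm:A}
Let $\Ga$ be an infinite, finitely generated group, and let $\Phi$ be the set of
summable, symmetric weight functions whose supports generate $\Ga$.
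\begin{enumerate}
\item If $\Ga$ is virtually indicable, the connective and bridge constants agree
for every $\phi\in\Phi$ and every length function.
\item For every such $\Ga$, virtually indicable or not, the connective constant
is continuous on $\Phi$ for the $L^1$ norm. Furthermore, for every length
function, the connective constant of $\phi$ is the limit of those of its
truncations.
\end{enumerate}
\end{theorem}

Part (a) settles the case left open in \cite[Remark 3.12]{GL}, and it has a short
proof. Part (b) rests on the principal result of the paper, Theorem
\ref{thm:hw}, which reads as follows for unweighted graphs.

\begin{theorem}\label{thm:B}
For $d\ge2$ there exists $C=C(d)$ such that every infinite, connected, transitive,
simple graph of degree $d$ satisfies
\[
\mu^n\le c_n\le e^{C\sqrt n}\mu^n,\qquad n\ge1 .
\]
If two such graphs $G$, $G'$ have isomorphic rooted balls of radius $r\ge 1$, then
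\[
|\log\mu(G)-\log\mu(G')|\le C/\sqrt r .
\]
\end{theorem}

In particular, $\mu$ is continuous under local convergence of infinite transitive
graphs. This is the locality conjecture of Benjamini \cite[Conj.\ 2.3]{Ben}.

The closest earlier result is the locality theorem of Grimmett and Li
\cite{GL-loc}. They obtain a bound of the same form for quasi-transitive graphs
with a unimodular, integer-valued height function. Their constant depends on the
height function, and their locality theorem accordingly assumes uniform control
of it along the sequence of graphs. Lindorfer \cite{Lin} removed the assumption
of unimodularity, and special families of Cayley graphs are treated in
\cite{GL-Cay,SXZ}. Many graphs have no height function at all, among them the
Cayley graphs of the Higman group \cite{GL-amen} and of all infinite, finitely
generated torsion groups \cite[Thm C]{AB}. Sharper estimates of $c_n/\mu^n$ are
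known in particular cases, such as $\ZZ^d$ \cite{Hut18,MS} and non-unimodular
graphs \cite{Hut19}; the point of Theorem \ref{thm:B} is its generality and
uniformity.

The proof distinguishes two cases. If the graph is non-unimodular, or has
polynomial growth on some large scale, we construct a real-valued height function
with uniformly bounded parameters. This uses the structure theorem of Tessera and
Tointon \cite{TT}, which is built on \cite{BGT}. We then apply the
generating-function form of the Hammersley--Welsh argument, which is found for
$\ZZ^d$ in \cite[eqn (3.1.13)]{MS} and \cite{Hut18}. A division into cases
according to growth appears also in the proof of locality for percolation
\cite{CMT,EH}.

The main new argument is for the remaining case, in which the graph grows quickly
on all large scales. Bridges are replaced by \emph{free} SAWs, from whose two ends
random walks have a fair chance of escaping disjointly. A capacity estimate shows
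that every SAW may be cut into a small number of free pieces and two short ends.
Conversely, free pieces may be joined by short stretches of random walk, and the
result is so nearly self-avoiding that loop-erasure removes little of it. (SAWs
whose ends can be continued to infinity were studied, by other methods, in
\cite{GHP}.)

The results are stated formally in Section \ref{sec:graphs} for transitive
graphs, and in Sections \ref{sec:groups} and \ref{sec:cont} for groups. Their
proofs occupy Sections \ref{sec:pfbridge}--\ref{sec:pfcont}.

\section{Weighted walks on transitive graphs}\label{sec:graphs}

A \emph{network} is a countably infinite set $V$, with a root $o$, together with
a symmetric function $\phi:V\times V\to[0,\oo)$ that vanishes on the diagonal. We
require that the group $\sA$ of permutations of $V$ preserving $\phi$ be
transitive, and that $W:=\sum_v\phi(o,v)$ satisfy $0<W<\oo$.

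An $n$-step \emph{walk} is a sequence $\om=(\om_0,\dots,\om_n)$ in $V$, and its
weight is $w(\om)=\prod_{i=1}^n\phi(\om_{i-1},\om_i)$. The weight of a set of
walks is the sum of the weights of its members. We write
$\om[s,t]=(\om_s,\dots,\om_t)$. A SAW is a walk with distinct vertices. Let
$c_n=c_n(\phi)$ be the weight of the set of $n$-step SAWs from $o$. Since
$c_{m+n}\le c_mc_n$,
\[
\mu=\mu(\phi):=\lim_{n\to\oo}c_n^{1/n}=\inf_{n\ge1}c_n^{1/n}.
\]

\begin{definition}
Let $\de\in(0,1)$, and let $G$ be the graph on $V$ in which $u\sim v$ if and only
if $\phi(u,v)\ge\de W$. The network belongs to the class $\sN_\de$ if $G$ is
connected.
\end{definition}

For a network in $\sN_\de$, the graph $G$ has degree at most $1/\de$, and $\sA$
acts on it transitively by automorphisms. Since $G$ contains an infinite path,
\begin{equation}\label{eq:mubounds}
\de W\le\mu\le W .
\end{equation}
Let $B(v,r)$ be the ball of $G$ with centre $v$ and radius $r$, and let
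$b(r)=|B(o,r)|$.

We recall some facts from \cite[Sect.\ 8.2]{LP}. With $\sA_v$ the stabilizer of
$v$, there is a function $h_{\rm mod}:V\to\RR$ such that
\begin{equation}\label{eq:mod}
h_{\rm mod}(v)-h_{\rm mod}(u)=\log\bigl(|\sA_vu|/|\sA_uv|\bigr),\qquad u,v\in V .
\end{equation}
The network is \emph{unimodular} if $h_{\rm mod}$ is constant. This is equivalent
to the mass-transport principle, namely that
\begin{equation}\label{eq:mtp}
\sum_v f(o,v)=\sum_v f(v,o)
\end{equation}
for all $f:V\times V\to[0,\oo]$ invariant under the diagonal action of $\sA$.

\begin{theorem}[Uniform Hammersley--Welsh bound]\label{thm:hw}
Let $\de\in(0,1)$.
\begin{enumerate}
\item There exists $C=C(\de)$ such that every network in $\sN_\de$ satisfies
\[
\mu^n\le c_n\le e^{C\sqrt n}\mu^n,\qquad n\ge1 .
\]
\item If a network in $\sN_\de$ is unimodular, and $\log b(r)/\log r\to\oo$, then
$\log(c_n/\mu^n)=O(n^\epsilon)$ for every $\epsilon>0$.
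\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $\phi$ to be the adjacency matrix and $\de=1/d$. The graphs $G$ and $G'$ have
the same value of $c_r$. By Theorem \ref{thm:hw}(a), both $\log\mu(G)$ and
$\log\mu(G')$ lie in the interval $[r^{-1}\log c_r-C/\sqrt r,\ r^{-1}\log c_r]$.
\end{proof}

\begin{remark}
Our constant $C(\de)$ is not effective, since those of \cite{TT} are not.
Nevertheless, the connective constant of a Cayley graph of an infinite, finitely
generated group with solvable word problem is a computable real number: an
algorithm needs only the counts $c_n$ and one integer exceeding $C(1/d)$.
\end{remark}

\section{Bridges on groups}\label{sec:groups}

We adopt the setting of \cite[Sect.\ 3]{GL}. Let $\Ga$ be an infinite, finitely
generated group with identity $\id$. Let $\Phi$ be the set of functions
$\phi:\Ga\to[0,\oo)$ such that $\phi(\id)=0$, $\phi(\gamma)=\phi(\gamma^{-1})$,
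$\|\phi\|_1:=\sum_\gamma\phi(\gamma)<\oo$, and $\supp(\phi)$ generates $\Ga$. Each
$\phi\in\Phi$ defines a unimodular network on $\Ga$, with
$\phi(u,v)=\phi(u^{-1}v)$. The support of $\phi$ contains a finite symmetric
generating set $S$, and
\begin{equation}\label{eq:delta}
(\Ga,\phi)\in\sN_\de\qquad\text{whenever}\qquad 0<\de\le\min_{s\in S}\phi(s)/\|\phi\|_1 .
\end{equation}
Thus Theorem \ref{thm:hw}(a) applies to every $\phi\in\Phi$. So does part (b) if
$\Ga$ is not virtually nilpotent, by the form of Gromov's theorem in \cite{DW}.

Let $\Lambda$ be the set of \emph{length functions}, that is, symmetric functions
$\ell:\Ga\to(0,\oo)$ with $\ell_{\inf}:=\inf_\gamma\ell(\gamma)>0$. The length of
a SAW $\pi$ is $\ell(\pi)=\sum_i\ell(\pi_{i-1}^{-1}\pi_i)$. Let $\sigma_{m,c}$ be
the set of SAWs from $\id$ with length in $[m,m+c)$. It has finite weight, since
its members have boundedly many steps. For $c\ge1$, let
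\[
\mu_{\phi,\ell}=\limsup_{m\to\oo}w(\sigma_{m,c})^{1/m}.
\]
For $z>0$, write $\phi z^\ell$ for the function
$\gamma\mapsto\phi(\gamma)z^{\ell(\gamma)}$, which need not be summable. By the
root test,
\begin{equation}\label{eq:chi}
\chi_{\phi,\ell}(z):=\sum_{n\ge0}c_n(\phi z^\ell)\quad\text{is finite if }
z<1/\mu_{\phi,\ell},\text{ and infinite if }z>1/\mu_{\phi,\ell}.
\end{equation}
Hence $\mu_{\phi,\ell}\in(0,\oo)$ does not depend on $c$, and it equals
$\mu(\phi)$ when $\ell\equiv1$.

Suppose now that $\Ga$ is \emph{virtually indicable}, meaning that some normal
subgroup $\sH$ of finite index has a homomorphism onto $\ZZ$. A real function $h$
is called \emph{$\sH$-difference-invariant} if
$h(\alpha u)-h(\alpha v)=h(u)-h(v)$ for all $u$, $v$ and all $\alpha\in\sH$. Let
$h:\Ga\to\ZZ$ be the height function of \cite[Thm 3.2, Prop.\ 3.4]{GL}. It is
$\sH$-difference-invariant, and each vertex is joined by edges of positive weight
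to a strictly higher and to a strictly lower vertex.

A SAW $(\pi_0,\dots,\pi_n)$ is a \emph{bridge} if
$h(\pi_0)<h(\pi_i)\le h(\pi_n)$ for $1\le i\le n$. Let $\beta_{m,c}(v)$ be the set
of bridges from $v$ with length in $[m,m+c)$. By \cite[Thm 3.7(a)]{GL}, which does
not assume \eqref{eq:holder}, the \emph{bridge constant}
\begin{equation}\label{eq:beta}
\beta_{\phi,\ell}=\lim_{m\to\oo}w(\beta_{m,c}(v))^{1/m}
\end{equation}
exists for all large $c$, and is independent of such $c$ and of $v$.

\begin{theorem}[Bridge theorem]\label{thm:bridge}
Let $\Ga$ be finitely generated and virtually indicable, and let $\phi\in\Phi$
and $\ell\in\Lambda$. Then $\mu_{\phi,\ell}=\beta_{\phi,\ell}$, and
$w(\sigma_{m,c})^{1/m}\to\mu_{\phi,\ell}$ for all large $c$.
\end{theorem}

\begin{example}
Let $\Ga=\ZZ$, $h(n)=n$, $\ell\equiv1$, and $\phi(n)=|n|^{-a}$ for $n\ne0$, where
$a>1$. Theorem \ref{thm:bridge} applies, although \eqref{eq:holder} fails for
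every $\epsilon$.
\end{example}

\section{Continuity in the weight and length functions}\label{sec:cont}

No height function is present in this section.

\begin{theorem}[Continuity theorem]\label{thm:cont}
Let $\Ga$ be infinite and finitely generated. Let $(\phi_j,\ell_j)$ and
$(\phi,\ell)$ lie in $\Phi\times\Lambda$, and suppose that $\phi_j\to\phi$ and
$\ell_j\to\ell$ pointwise on $\supp(\phi)$.
\begin{enumerate}
\item We have that $\liminf_j\mu_{\phi_j,\ell_j}\ge\mu_{\phi,\ell}$.
\item If also $\|\phi_jz^{\ell_j}-\phi z^\ell\|_1\to0$ for every
$z\in(0,1/\mu_{\phi,\ell})$, then $\mu_{\phi_j,\ell_j}\to\mu_{\phi,\ell}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:cont}
Let $\Ga$ be infinite and finitely generated.
\begin{enumerate}
\item The function $\phi\mapsto\mu(\phi)$ is continuous on $(\Phi,\|\cdot\|_1)$.
\item Let $(\phi,\ell)\in\Phi\times\Lambda$ and $\phi^\eta=\phi\,1(\phi\ge\eta)$.
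Then $\mu_{\phi^\eta,\ell}\to\mu_{\phi,\ell}$ as $\eta\downarrow0$.
\item If $\supp(\phi_j)=\supp(\phi)$, and $\phi_j/\phi\to1$ and $\ell_j/\ell\to1$
uniformly on this set, then $\mu_{\phi_j,\ell_j}\to\mu_{\phi,\ell}$.
\end{enumerate}
\end{corollary}

\begin{proof}
We check the hypothesis of Theorem \ref{thm:cont}(b). This is immediate in (a).
Let $z<z'<1/\mu_{\phi,\ell}$, so that $\phi(z')^\ell$ is summable by
\eqref{eq:chi}. In (b) we have $\phi^\eta z^\ell\le\phi(z')^\ell$, and in (c) we
have $\phi_jz^{\ell_j}\le2\phi(z')^\ell$ for large $j$. Now use dominated
convergence.
\end{proof}

The convergence in (c) is that of the distance function of \cite{GL}, so that (c)
contains \cite[Thm 4.1]{GL}. Part (b) was proved in \cite[Prop.\ 7.4]{GL} for
virtually indicable groups, subject to \eqref{eq:holder} and to the condition that
$\ell(\gamma)\to\oo$ as $\phi(\gamma)\to0$. The last condition excludes
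$\ell\equiv1$ whenever $\phi$ has infinite support.

\section{Proof of Theorem \ref{thm:bridge}}\label{sec:pfbridge}

Condition \eqref{eq:holder} is used in \cite{GL} to count partitions of the total
change in height. As in \cite[eqn (3.1.13)]{MS}, generating functions make this
count unnecessary. Following \cite{Lin}, we keep both upward and downward pieces,
and never reflect one into the other.

Let $h:V\to\RR$. A SAW $(\pi_0,\dots,\pi_n)$ with $n\ge1$ is an \emph{ascent} if
$h(\pi_0)\le h(\pi_i)\le h(\pi_n)$ for all $i$, and a \emph{descent} if its
reversal is an ascent. A \emph{crossing} is an ascent or a descent, and its
\emph{span} is $|h(\pi_n)-h(\pi_0)|$. The weights in the next lemma need not be
summable.

\begin{lemma}\label{lem:gf}
Let $\sH$ be a group of weight-preserving permutations of $V$, with orbit
representatives $o_1,\dots,o_M$, and let $h$ be $\sH$-difference-invariant. Let
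$U$ be the total weight of the crossings that start in $\{o_1,\dots,o_M\}$. The
set of all SAWs from a given vertex has weight at most $e^{3U}$.
\end{lemma}

\begin{proof}
Let $\pi$ be an $n$-step SAW, and let $t_0$ be the last time at which $h$ is
minimal on $\pi$. While $t_j<n$, let $t_{j+1}$ be the last time at which $h$
attains its maximum (for even $j$) or minimum (for odd $j$) on $\pi[t_j,n]$. This
cuts $\pi[t_0,n]$ into crossings with strictly decreasing spans.

If $t_0>0$, let $s$ be the first time at which $h$ attains its maximum on
$\pi[0,t_0]$. Then $s<t_0$, and $\pi[s,t_0]$ is a descent. The reversal of
$\pi[0,s]$ starts at its unique highest vertex. The above procedure, applied to
this reversal and to $-h$, cuts $\pi[0,s]$ into crossings with strictly
increasing spans.

Thus $\pi$ is the concatenation of three (possibly empty) strings of crossings,
and the spans are strictly monotone within each string. Let $U_a$ be the
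contribution to $U$ from crossings with span $a$. The crossings with span $a$ from
any given vertex have weight at most $U_a$. On summing over the pieces from last
to first, we find that each string contributes a factor at most
$\prod_a(1+U_a)\le e^U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}]
Let $0<z<1/\beta_{\phi,\ell}$, and use the weights $\phi z^\ell$. By
\eqref{eq:beta}, the bridges from any given vertex have finite total weight. For
each orbit representative $o_i$ of $\sH$, choose $u_i$ with $\phi(u_i,o_i)>0$ and
$h(u_i)<h(o_i)$. Prefixing $u_i$ turns an ascent from $o_i$ into a bridge from
$u_i$. Hence the ascents from $\{o_1,\dots,o_M\}$ have finite total weight.

Since $\sH$ acts freely, each $\sH$-orbit of walks has exactly one member starting
in $\{o_1,\dots,o_M\}$. Reversal is a weight-preserving bijection between orbits
of ascents and orbits of descents. Therefore $U<\oo$, and
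$\chi_{\phi,\ell}(z)<\oo$ by Lemma \ref{lem:gf}. It follows by \eqref{eq:chi} that
$\mu_{\phi,\ell}\le\beta_{\phi,\ell}$. On the other hand,
$\beta_{m,c}(\id)\subseteq\sigma_{m,c}$, so that
$\liminf_mw(\sigma_{m,c})^{1/m}\ge\beta_{\phi,\ell}$ for large $c$.
\end{proof}

\section{Proof of Theorem \ref{thm:hw}}\label{sec:pfhw}

The ratio $c_n/\mu^n$ is unchanged when $\phi$ is multiplied by a constant. In
this section and the next, we therefore consider a network in $\sN_\de$ with
$W=1$. By \eqref{eq:mubounds}, $\de\le\mu\le1$. The theorem is a consequence of
two propositions.

\begin{proposition}\label{prop:slow}
There is an absolute constant $r_0$ with the following property. If the network is
not unimodular, or if $b(r)\le r^{240}$ for some integer $r\ge r_0$, then
$c_n\le e^{C\sqrt n}\mu^n$ for $n\ge1$, where $C=C(\de)$.
\end{proposition}

\begin{proposition}\label{prop:fast}
Let $D\ge60$ and $r_1\ge1$. If the network is unimodular, and $b(r)\ge r^{4D}$ for
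all integers $r\ge r_1$, then $c_n\le\exp(Cn^{30/D})\mu^n$ for $n\ge1$, where
$C=C(\de,D,r_1)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:hw}]
A network not covered by Proposition \ref{prop:slow} is covered by Proposition
\ref{prop:fast} with $D=60$ and $r_1=r_0$. This proves (a). Under the hypothesis
of (b), Proposition \ref{prop:fast} applies for every $D$, with suitable $r_1$.
\end{proof}

The rest of this section contains the proof of Proposition \ref{prop:slow}, which
follows at once from Lemmas \ref{lem:height} and \ref{lem:exists} below.

\begin{definition}
Let $\ka\ge1$ be an integer. A \emph{$\ka$-height function} is a pair $(h,\sH)$,
where $\sH\le\sA$ has at most $\ka$ orbits and $h:V\to\RR$ is
$\sH$-difference-invariant, such that
\begin{enumerate}
\item $|h(u)-h(v)|\le\ka$ whenever $u\sim v$,
\item every $v$ has neighbours $u$, $u'$ in $G$ with $h(u)+1\le h(v)\le h(u')-1$.
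\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:height}
If there is a $\ka$-height function, then $c_n\le e^{C\sqrt n}\mu^n$ for $n\ge1$,
where $C=C(\ka,\de)$.
\end{lemma}

\begin{proof}
Let $o_1,\dots,o_M$ represent the orbits of $\sH$, and let $r=2\ka^2+\ka$. We
claim first, as in \cite[Prop.\ 3.2]{GL-loc}, that for all $i$, $j$ there is a SAW
of $G$, with at most $r$ steps, from $o_j$ to a strictly higher vertex of
$\sH o_i$, whose other vertices have heights strictly between those of its ends.

Take $\ka^2$ steps from $o_j$, each raising $h$ by at least $1$, and arrive at $x$.
Take $\ka^2$ steps from $o_i$, each lowering $h$ by at least $1$, and arrive at
$y$. Since $G/\sH$ is connected, $G$ contains a path of at most $\ka-1$ steps from
$x$ to $\alpha y$, for some $\alpha\in\sH$. Heights on this path differ by less
than $\ka^2$. Walk from $o_j$ to $x$, then to $\alpha y$, and then to $\alpha o_i$
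along the reversed image under $\alpha$ of the path from $o_i$ to $y$. All
intermediate heights are strictly between $h(o_j)$ and $h(\alpha o_i)$, and the
claim follows on erasing loops.

Fix such a SAW, with $s$ steps say, and for each vertex of $\sH o_j$ fix an
$\sH$-image of it starting there. Let $a_n^{ij}$ be the weight of the $n$-step
ascents from $o_i$ that end in $\sH o_j$. By alternating such ascents (from
vertices of $\sH o_i$) with the fixed connecting SAWs, $t$ times, we obtain
distinct SAWs with $t(n+s)$ steps. Hence $(a^{ij}_n\de^s)^t\le c_{t(n+s)}$. Let
$t\to\oo$ to find that $a_n^{ij}\le\de^{-r}\mu^n$. The same holds for descents,
since $(-h,\sH)$ is also a $\ka$-height function.

By Lemma \ref{lem:gf} with the weights $z\phi$,
\[
c_nz^n\le\exp\left(\frac{6\ka^2\de^{-r}}{1-z\mu}\right),\qquad 0<z<1/\mu .
\]
Choose $z\mu=1-1/(2\sqrt n)$, so that $(z\mu)^{-n}\le e^{\sqrt n}$. The claim
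follows with $C=1+12\ka^2\de^{-r}$.
\end{proof}

We shall use the following special case of \cite[Cor.\ 2.4]{TT}.

\begin{theorem}[Tessera and Tointon]\label{thm:TT}
There exist absolute constants $r_0$, $\ka_0$ such that the following holds. Let
$G$ be a connected, locally finite graph with a transitive group $\sA$ of
automorphisms, and suppose $b(r)\le r^{240}$ for some integer $r\ge r_0$. There is
a normal subgroup $\sK$ of $\sA$, with finite orbits, such that $\sA/\sK$ is
finitely generated, has a nilpotent normal subgroup of index at most $\ka_0$, and
acts with finite stabilizers on the set of $\sK$-orbits.
\end{theorem}

\begin{lemma}\label{lem:exists}
Under the hypotheses of Proposition \ref{prop:slow}, with $r_0$ as in Theorem
\ref{thm:TT}, there is a $\ka$-height function with
$\ka=\lceil2\ka_0^2/\de\rceil$.
\end{lemma}

\begin{proof}
Suppose first that the network is not unimodular. As in \cite{Hut19}, we use the
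function $h_{\rm mod}$ of \eqref{eq:mod}, which is non-constant and
$\sA$-difference-invariant. Let $L>0$ be its greatest increment along an edge of
$G$. By transitivity, increments $L$ and $-L$ occur at every vertex. Thus
$(h_{\rm mod}/L,\sA)$ is a $1$-height function, and hence a $\ka$-height function.

Suppose now that the network is unimodular, and apply Theorem \ref{thm:TT}. The
group $\sA/\sK$ is infinite, since it is transitive on the infinitely many
$\sK$-orbits. Its nilpotent subgroup of finite index is therefore infinite and
finitely generated, and so has a homomorphism onto $\ZZ$. Let $\sH$ be the
preimage of this subgroup in $\sA$. Then $\sH$ is normal with index at most
$\ka_0$, and there is a surjective homomorphism $\psi:\sH\to\ZZ$ that vanishes on
$\sK$. It vanishes also on vertex stabilizers, since these have finite images in
$\sA/\sK$. Let $o_1,\dots,o_M$ represent the orbits of $\sH$, where $M\le\ka_0$.
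The formula $h_0(\alpha o_i)=\psi(\alpha)$, $\alpha\in\sH$, defines an unbounded,
$\sH$-difference-invariant function.

We next make $h_0$ harmonic, an idea taken from \cite{GL-Cay}. Let
$\Delta f(v)=\sum_{u\sim v}(f(u)-f(v))$, and let $T$ be a set of coset
representatives of $\sH$ in $\sA$. If $f$ is $\sH$-difference-invariant, the
function
\[
(u,v)\mapsto1(u\sim v)\sum_{\gamma\in T}\bigl(f(\gamma v)-f(\gamma u)\bigr)^+
\]
is $\sA$-invariant, and \eqref{eq:mtp} gives
$\sum_{\gamma\in T}\Delta f(\gamma o)=0$. On the $M$-dimensional space of
$\sH$-invariant functions, the kernel of $\Delta$ consists of the constants, by
the maximum principle. Its image is therefore the hyperplane
$\{g:\sum_{\gamma\in T}g(\gamma o)=0\}$, which contains $\Delta h_0$. On adding a
suitable $\sH$-invariant function to $h_0$, we obtain an unbounded,
$\sH$-difference-invariant $g$ with $\Delta g=0$. We rescale so that the greatest
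increment of $g$ along an edge of $G$ is $1$, attained on an edge at $x$, say.

It remains to obtain large increments at every vertex. Choose $\gamma_i\in\sA$
with $\gamma_io_i=x$, and let $g_i=g\circ\gamma_i$. Each $g_i$ is harmonic, and is
$\sH$-difference-invariant since $\sH$ is normal. Its increments have modulus at
most $1$, with equality on some edge $e_i$ at $o_i$. Let $h=\sum_i\xi_ig_i$, where
the $\xi_i$ are independent and uniform on $[-1,1]$. The increment of $h$ along
$e_i$ has modulus less than $1/(2M)$ with probability at most $1/(2M)$. We may
therefore fix the $\xi_i$ so that this happens for no $i$.

Every vertex now meets an edge with increment at least $1/(2M)$ in modulus. The
increments at a vertex sum to $0$, and there are at most $1/\de$ of them. Hence
one is at least $\de/(2M)$, and one is at most $-\de/(2M)$. All have modulus at
most $M$, and thus $(2Mh/\de,\sH)$ is a $\ka$-height function.
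\end{proof}

\section{Proof of Proposition \ref{prop:fast}}\label{sec:pffast}

Assume the hypotheses of the proposition. The letter $C$ denotes finite constants
that depend only on $\de$, $D$, $r_1$, and may change from line to line.

Since $W=1$, the matrix $P=\phi$ is symmetric and stochastic. The weight of a walk
is the probability that the random walk with transition matrix $P$ begins by
following it. In particular, $c_n$ is non-increasing and at most $1$. Let
$p_t=\sup_{x,y}P^t(x,y)$, which is non-increasing in $t$. We write $\|\cdot\|$ for
the $L^2(V)$ norm, and note two consequences of \eqref{eq:mtp}.
\begin{itemize}
\item[(U1)] Every $\sA$-invariant stochastic matrix $R$ is doubly stochastic.
Hence $f\mapsto fR$ increases neither the supremum norm nor the $L^2$ norm.
\item[(U2)] If $\Pi$ is an $\sA$-invariant set of $n$-step walks, the weight of
$\{\om\in\Pi:\om_t=o\}$ does not depend on $t$.
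\end{itemize}

The first lemma is a weak form of a standard estimate \cite{CSC,Var}. A proof is
included to make plain the dependence of the constant.

\begin{lemma}\label{lem:heat}
We have that $p_t\le Ct^{-D}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Let $f$ be a probability vector, and let
$\sE(f)=\frac12\sum_{u,v}P(u,v)(f(u)-f(v))^2$. Let $f_r(x)$ be the mean of $f$ on
$B(x,r)$, so that $\|f_r\|^2\le1/b(r)$. Given $x$, choose a uniform vertex of
$B(x,r)$, and a uniform geodesic of $G$ from $x$ to that vertex. Repeat its final
vertex as necessary to obtain a sequence $x=\zeta_0,\zeta_1,\dots,\zeta_r$. With
$g(v)=\sum_{u\sim v}(f(u)-f(v))^2$, the Cauchy--Schwarz inequality and (U1) give
\[
\|f-f_r\|^2\le r\sum_{i<r}\sum_x\EE_x\,g(\zeta_i)=r^2\sum_vg(v)\le\frac{2r^2}\de\sE(f).
\]
Hence $\|f\|^2\le4r^2\sE(f)/\de+2/b(r)$.

Apply this to $f=e^{-t(I-P)}(o,\cdot)$. The function $u(t)=\|f\|^2$ satisfies
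$u'(t)=-2\sE(f)$, and therefore $u(t)\le e^{-\de t/(2r^2)}+2/b(r)$. With
$r=\lceil t^{1/4}\rceil$, this gives $u(t)\le Ct^{-D}$ for $t>0$.

Now $u(n/4)=\EE\,P^J(o,o)$, where $J$ is Poisson with mean $n/2$. With probability
at least $\frac14$, $J$ is even and at most $2n$. Since $P^{2j}(o,o)=p_{2j}$ by
the Cauchy--Schwarz inequality, we deduce that $p_{2n+1}\le p_{2n}\le4u(n/4)$.
\end{proof}

We shall bound $c_N$. Let
\begin{equation}\label{eq:k}
k=\lceil KN^{6/D}\rceil,\qquad q=\frac1{4k},\qquad \tau=\sum_{t\ge k}p_t ,
\end{equation}
where $K=K(\de,D,r_1)\ge1$ will be fixed at \eqref{eq:bad} below. Until then,
constants $C$ do not depend on $K$. Note that $k^{D/2}\ge K^{D/2}N^3$ and
$\tau\le Ck^{1-D}$. We take $K$ large enough that
\begin{equation}\label{eq:tau}
(N+1)\tau\le1 .
\end{equation}
Since $c_N\le1\le\de^{-N}\mu^N$, bounded values of $N$ may be ignored. We may thus
assume that $N\ge2$ and $k\le N$.

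\begin{definition}
Let $\pi$ be an $m$-step SAW with $m\ge1$. Under $\PP_\pi$, let $X$ and $Y$ be
independent random walks started at $\pi_0$ and $\pi_m$. Let $E_s$ be the event
that the three sets
\[
\{X_1,\dots,X_s\},\qquad\{\pi_0,\dots,\pi_m\},\qquad\{Y_1,\dots,Y_s\}
\]
are pairwise disjoint. We call $\pi$ \emph{free} if $\PP_\pi(E_k)\ge q^2/2$.
\end{definition}

Freeness is preserved by $\sA$ and by reversal. Let $F_m$ be the weight of the set
of free $m$-step SAWs from $o$. The following two lemmas are the heart of the
proof.

\begin{lemma}[Cutting]\label{lem:cut}
Let $L=1024k^5$ and $J=\lfloor16k\log(N+1)\rfloor$. For every $N$-step SAW $\pi$,
there exist $0\le j\le J$ and times $0\le s_0<s_1<\dots<s_j\le N$ such that
$s_0<L$, $N-s_j<L$, and $\pi[s_{i-1},s_i]$ is free for $1\le i\le j$.
\end{lemma}

\begin{lemma}[Joining]\label{lem:join}
We have that $F_m\le e^{Ck\log N}\mu^m$ for $1\le m\le N$.
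\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:fast}]
There are at most $(N+1)^{J+1}$ choices for the times in Lemma \ref{lem:cut}. By
transitivity and Lemma \ref{lem:join}, the SAWs from $o$ corresponding to a given
choice have total weight at most
\[
c_{s_0}\,c_{N-s_j}\prod_{i=1}^jF_{s_i-s_{i-1}}
\le e^{CJk\log N}\mu^{s_j-s_0}\le e^{CJk\log N}\de^{-2L}\mu^N .
\]
Hence $\log(c_N/\mu^N)\le C\bigl(k^2(\log N)^2+k^5\bigr)\le CN^{30/D}$, by
\eqref{eq:k}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
For finite $S\subset V$ and $x\in S$, let $e_S(x)$ be the probability that the
random walk from $x$ avoids $S$ at all positive times. Call $x$ \emph{exposed} in
$S$ if $e_S(x)\ge q$. In this case, $x$ is exposed in every subset of $S$ that
contains it.

Let $1\le|S|\le N+1$. The walk is transient by Lemma \ref{lem:heat}. Start it at
$y\in S$, decompose according to its last visit to $S$, and sum over $y$. By the
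symmetry of $P$ and \eqref{eq:tau},
\[
|S|=\sum_{x\in S}e_S(x)\sum_{t\ge0}\sum_{y\in S}P^t(y,x)
\le(k+|S|\tau)\sum_{x\in S}e_S(x)\le2k\sum_{x\in S}e_S(x).
\]
Unexposed vertices contribute at most $|S|/(4k)$ to the last sum, whence
\begin{equation}\label{eq:exposed}
\text{at least $|S|/(4k)$ vertices are exposed in $S$.}
\end{equation}

Let $I(x,y)$ be the probability that $\{X_0,\dots,X_k\}$ meets
$\{Y_0,\dots,Y_k\}$, for independent random walks from $x$ and $y$. Call $y$
\emph{close} to $x$ if $I(x,y)>q^2/2$. We have
$I(x,y)\le\sum_{s,t=0}^kP^{s+t}(x,y)$, so that $\sum_yI(x,y)\le4k^2$. Therefore,
\begin{equation}\label{eq:close}
\text{at most $128k^4$ vertices are close to $x$,}
\end{equation}
and $x$ is one of them.

Let $\pi$ be an $N$-step SAW. Suppose that $\pi_t$ is exposed in
$S=\{\pi_t,\dots,\pi_N\}$, and that $|S|\ge L$. By
\eqref{eq:exposed}--\eqref{eq:close}, at least $|S|/(8k)$ vertices are exposed in
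$S$ and not close to $\pi_t$. Let $\pi_{t'}$ be the last of these, so that
$t'-t\ge|S|/(8k)$. Independent random walks from $\pi_t$ and $\pi_{t'}$ both avoid
$S$ at all positive times with probability at least $q^2$. Their first $k$ steps
meet with probability at most $q^2/2$. Hence $\pi[t,t']$ is free. Moreover,
$\pi_{t'}$ is exposed in $S'=\{\pi_{t'},\dots,\pi_N\}$, and
$|S'|\le(1-1/(8k))|S|$.

By \eqref{eq:exposed}, some $\pi_{t_0}$ is exposed in $\{\pi_0,\dots,\pi_N\}$.
Start at $t=t_0$, and iterate the above step until fewer than $L$ vertices remain.
This produces at most $8k\log(N+1)$ free pieces. Apply the same procedure to the
reversal of $\pi[0,t_0]$.
\end{proof}

For Lemma \ref{lem:join}, we need to know that walks with few loops are not much
more numerous than SAWs. The step from time $t$ to time $t+1$ of an $n$-step walk
$\om$ is a \emph{cut step} if $\om[0,t]$ and $\om[t+1,n]$ have no common vertex.

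\begin{lemma}\label{lem:erase}
Let $0\le a\le n$. The $n$-step walks from $o$ with at least $n-a$ cut steps have
total weight at most $c_{n-a}\sum_{j\le a}\binom nj$.
\end{lemma}

\begin{proof}
We use loop-erasure (see \cite{Law}). Let $t_0$ be the time of the last visit to
$\om_0$. While $t_i<n$, let $t_{i+1}$ be the time of the last visit to
$\om_{t_i+1}$. The vertices $\pi_i=\om_{t_i}$ form a SAW, and $\om$ is obtained
from $\pi$ by inserting a closed walk (possibly with no steps) at each $\pi_i$. No
step of an inserted closed walk is a cut step. Hence $\pi$ has $n-j$ steps, for
some $j\le a$.

Given $j$, there are at most $\binom nj$ choices for the lengths $l_i$ of the
closed walks. Given these and $\pi$, the corresponding $\om$ have total weight at
most $w(\pi)\prod_iP^{l_i}(\pi_i,\pi_i)\le w(\pi)$. Sum over $\pi$, and use the
fact that $c_{n-j}\le c_{n-a}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:join}]
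We may assume $F_m>0$. Let $\lambda=m+4k$, so that $\lambda+1\le6N$.

\smallskip\noindent\emph{Step 1: blocks.}
Divide a $\lambda$-step walk $\om$ into its \emph{left leg} $\om[0,2k-1]$, its
\emph{core} $\om[2k,2k+m]$, and its \emph{right leg} $\om[2k+m+1,\lambda]$. Call
$\om$ a \emph{block} if its core is a free SAW, and the vertex-sets of
\[
\om[k,2k-1],\qquad\om[2k,2k+m],\qquad\om[2k+m+1,\lambda-k]
\]
are pairwise disjoint. A block is \emph{sound} if the vertex-sets of its two
entire legs and its core are pairwise disjoint.

Let $Z$ be the weight of the set of blocks from $o$. By (U2) with $t=2k$, and the
symmetry of $P$,
\begin{equation}\label{eq:Z}
Z=\sum_\pi w(\pi)\PP_\pi(E_k)\ge\tfrac12q^2F_m ,
\end{equation}
where the sum is over free $m$-step SAWs from $o$. A \emph{random block} from $x$
takes the value $\om$ with probability $w(\om)/Z$, for each block $\om$ from $x$.

On $E_k\setminus E_{2k}$, there exists $s\in(k,2k]$ such that either $X_s$ lies in
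$\pi$ or $Y[1,2k]$, or $Y_s$ lies in $\pi$ or $X[1,2k]$. This has probability at
most $2(\lambda+1)\tau$. By (U2) again, and \eqref{eq:Z}, a random block is
unsound with probability
\begin{equation}\label{eq:unsound}
\frac1Z\sum_\pi w(\pi)\PP_\pi(E_k\setminus E_{2k})
\le\frac{4(\lambda+1)\tau}{q^2}\le CNk^{3-D}.
\end{equation}

\smallskip\noindent\emph{Step 2: blocks spread out.}
The property of being a block depends only on $\om[k,\lambda-k]$. A random block
is therefore generated in three stages: $k$ steps of random walk, then a middle
section with an $\sA$-invariant law given its first vertex, and then $k$ further
steps of random walk. The transition matrix from its first to its last vertex has
the form $Q=P^kRP^k$, with $R$ stochastic and $\sA$-invariant. We claim that
\begin{equation}\label{eq:Q}
\sup_{x,y}Q^g(x,y)\le Ck^{-D/2}g^{-D/4},\qquad g\ge1 .
\end{equation}

Let $s\ge1$ be an integer. We have $\theta\le1-1/s+\theta^s/s$ for
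$\theta\in[0,1]$. By (U1), and the spectral theorem applied to $P^{2k}$, every
probability vector $f$ satisfies
\[
\|fQ\|^2\le\|fP^k\|^2\le\Bigl(1-\frac1s\Bigr)\|f\|^2+\frac1s\|fP^{ks}\|^2
\le\Bigl(1-\frac1s\Bigr)\|f\|^2+\frac{p_{ks}}s .
\]
Since $\|Q(x,\cdot)\|^2\le p_k$, iteration gives
$\|Q^g(x,\cdot)\|^2\le e^{-(g-1)/s}p_k+p_{ks}$. Take $s=\lceil\sqrt g\rceil$ and
apply Lemma \ref{lem:heat} to obtain \eqref{eq:Q}.

\smallskip\noindent\emph{Step 3: a chain of blocks.}
Let $\om^1$ be a random block from $o$. Given $\om^1,\dots,\om^i$, let $\om^{i+1}$
be a random block from the last vertex of $\om^i$. Let $\Omega$ be the
concatenation of $\om^1,\dots,\om^M$. It has $\lambda M$ steps, and each of its
possible values $\om$ has probability $w(\om)/Z^M$.

For $a+2\le a'$, we say that the pair $(a,a')$ \emph{clashes} if $\om^a$ meets
$\om^{a'}$. We say that $(a,a+1)$ clashes if either
\begin{itemize}
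\item[(i)] the left leg or the core of $\om^a$ meets $\om^{a+1}$, or
\item[(ii)] $\om^a$ meets the core or the right leg of $\om^{a+1}$.
\end{itemize}
We now bound the probabilities of these events.

For (i), condition on $\om^a[0,\lambda-k]$. The conditional mass function of the
first vertex of $\om^{a+1}$ is at most $p_k$ everywhere. By (U1), the same is true
of $\om_t^{a+1}$ for each $t$. For (ii), condition on $\om^a$. The conditional mass
function of $\om^{a+1}_k$ is at most $p_k$, and by (U1) so is that of
$\om_t^{a+1}$ for each $t\ge k$. Thus $(a,a+1)$ clashes with probability at most
$2(\lambda+1)^2p_k$.

Let $a'=a+1+g$ with $g\ge1$. Given $\om^a$, with last vertex $x$, the first vertex
of $\om^{a'}$ has mass function $Q^g(x,\cdot)$. By (U1) and \eqref{eq:Q}, the pair
$(a,a')$ clashes with probability at most $C(\lambda+1)^2k^{-D/2}g^{-D/4}$.

Call the index $i$ \emph{bad} if $\om^i$ is unsound, or if some pair $(a,a')$ with
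$a\le i\le a'$ clashes. At most $g+2$ such pairs have $a'=a+1+g$. By
\eqref{eq:unsound} and the above,
\begin{align}
\PP(i\text{ is bad})
&\le CNk^{3-D}+CN^2k^{-D}+CN^2k^{-D/2}\sum_{g\ge1}(g+2)g^{-D/4}\notag\\
&\le CN^2k^{-D/2}\le\frac{CK^{-D/2}}N\le\frac1{2N},\label{eq:bad}
\end{align}
where we now fix $K$ large enough for the last inequality. This bound is uniform
in $i$ and $M$.

\smallskip\noindent\emph{Step 4: erasing the loops.}
If $i$ is not bad, then the part of $\Omega$ before the core of $\om^i$, that core,
and the part of $\Omega$ after it are pairwise disjoint. Since the core is a SAW,
all its $m$ steps are cut steps of $\Omega$. By \eqref{eq:bad} and Markov's
inequality, with probability at least $\frac12$ there are at most $M/N$ bad
indices. On this event, $\Omega$ has at least $mM-mM/N\ge(m-1)M$ cut steps.

Apply Lemma \ref{lem:erase} with $n=\lambda M$ and $a=(4k+1)M$. Since
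$\sum_{j\le a}\binom nj\le N^a(1+1/N)^n$ and $\lambda\le5N$, we obtain
\[
\tfrac12Z^M\le N^{(4k+1)M}e^{5M}c_{(m-1)M}.
\]
Take $M$th roots and let $M\to\oo$, to find that $Z\le e^5N^{4k+1}\mu^{m-1}$. By
\eqref{eq:Z},
\[
F_m\le32e^5\de^{-1}k^2N^{4k+1}\mu^m ,
\]
and the lemma is proved.
\end{proof}

\section{Proof of Theorem \ref{thm:cont}}\label{sec:pfcont}

(a) Let $0<z<z'$ be such that $z'\mu_{\phi_j,\ell_j}<1$ for infinitely many $j$,
and restrict attention to these $j$. By \eqref{eq:chi}, it suffices to show that
$\chi_{\phi,\ell}(z)<\oo$. Write
\[
\phi^*=\phi z^\ell,\qquad\phi_j^*=\phi_j(z')^{\ell_j},\qquad
\rho=(z/z')^{\ell_{\inf}/2}<1 .
\]
Since $\chi_{\phi_j,\ell_j}(z')<\oo$, the function $\phi_j^*$ is summable and
$\mu(\phi_j^*)\le1$.

Let $\theta\in\Phi$ have finite support and satisfy $\theta\le\phi^*$. On
$\supp(\phi)$ we have $\lim_j\phi_j^*\ge\rho^{-2}\phi^*$, and hence
$\theta\le\rho\phi_j^*$ for large $j$. Therefore $\mu(\theta)\le\rho$. By Theorem
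\ref{thm:hw}(a),
\begin{equation}\label{eq:theta}
c_n(\theta)\le e^{C(\de)\sqrt n}\rho^n\qquad\text{if }(\Ga,\theta)\in\sN_\de .
\end{equation}
Fix a finite symmetric generating set $S\subseteq\supp(\phi)$.

We show first that $\phi^*$ is summable. Suppose it is not. For each $n$, the
function $\min\{\phi^*,1/n\}$ is then not summable either. Hence there is a
non-negative, symmetric $\theta_n\le\min\{\phi^*,1/n\}$, with finite support
disjoint from $S$, such that $\|\theta_n\|_1=2$. Let $\theta=\phi^*1_S+\theta_n$.
By \eqref{eq:delta}, inequality \eqref{eq:theta} holds with $\de$ independent of
$n$. However, at each of its first $n$ steps a SAW must avoid at most $n$
vertices, so that $c_n(\theta)\ge c_n(\theta_n)\ge(2-1)^n=1$. This is a
contradiction for large $n$.

Now let $\theta=\phi^*1_T$, where $T$ is finite and symmetric and contains $S$. By
\eqref{eq:delta}, inequality \eqref{eq:theta} holds with
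$\de=\min_S\phi^*/\|\phi^*\|_1$, which is independent of $T$. Let $T\uparrow\Ga$.
By monotone convergence, $c_n(\phi^*)\le e^{C(\de)\sqrt n}\rho^n$, and thus
$\chi_{\phi,\ell}(z)<\oo$.

\smallskip
(b) Let $0<z<1/\mu_{\phi,\ell}$. By \eqref{eq:chi}, there exists $n\ge1$ with
$c_n(\phi z^\ell)<1$. For summable weights $\theta$, $\theta'$, a telescoping sum
gives
\[
|c_n(\theta)-c_n(\theta')|\le n\|\theta-\theta'\|_1
\max\{\|\theta\|_1,\|\theta'\|_1\}^{n-1}.
\]
Hence, for large $j$, the function $\phi_jz^{\ell_j}$ is summable and
$c_n(\phi_jz^{\ell_j})<1$. By submultiplicativity,
$\chi_{\phi_j,\ell_j}(z)<\oo$, so that $\mu_{\phi_j,\ell_j}\le1/z$. Therefore
$\limsup_j\mu_{\phi_j,\ell_j}\le\mu_{\phi,\ell}$, and the claim follows by part
(a). \qed

\begin{thebibliography}{99}

\bibitem{AB} N. Aubrun and N. Bitar, \emph{Self-avoiding walks on Cayley graphs
through the lens of symbolic dynamics}, 2024, arXiv:2402.13944.

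\bibitem{Ben} I. Benjamini, \emph{Euclidean vs.\ graph metric}, Erd\H os
Centennial, Bolyai Soc. Math. Stud. 25, Springer, 2013, 35--57.

\bibitem{BGT} E. Breuillard, B. Green, and T. Tao, \emph{The structure of
approximate groups}, Publ. Math. IH\'ES \textbf{116} (2012), 115--221.

\bibitem{CMT} D. Contreras, S. Martineau, and V. Tassion, \emph{Locality of
percolation for graphs with polynomial growth}, Electron. Commun. Probab.
\textbf{28} (2023), 1--9.

\bibitem{CSC} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les
groupes et les vari\'et\'es}, Rev. Mat. Iberoam. \textbf{9} (1993), 293--314.

\bibitem{DW} L. van den Dries and A. J. Wilkie, \emph{Gromov's theorem on groups
of polynomial growth and elementary logic}, J. Algebra \textbf{89} (1984),
349--374.

\bibitem{EH} P. Easo and T. Hutchcroft, \emph{The critical percolation probability
is local}, 2023, arXiv:2310.10983.

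\bibitem{GHP} G. R. Grimmett, A. E. Holroyd, and Y. Peres, \emph{Extendable
self-avoiding walks}, Ann. Inst. Henri Poincar\'e D \textbf{1} (2014), 61--75.

\bibitem{GL-Cay} G. R. Grimmett and Z. Li, \emph{Connective constants and height
functions for Cayley graphs}, Trans. Amer. Math. Soc. \textbf{369} (2017),
5961--5980.

\bibitem{GL-amen} G. R. Grimmett and Z. Li, \emph{Self-avoiding walks and
amenability}, Electron. J. Combin. \textbf{24} (2017), arXiv:1510.08659.

\bibitem{GL-loc} G. R. Grimmett and Z. Li, \emph{Locality of connective
constants}, Discrete Math. \textbf{341} (2018), 3483--3497.

\bibitem{GL} G. R. Grimmett and Z. Li, \emph{Weighted self-avoiding walks},
J. Algebraic Combin. \textbf{52} (2020), 77--102, arXiv:1804.05380.

\bibitem{HW} J. M. Hammersley and D. J. A. Welsh, \emph{Further results on the
rate of convergence to the connective constant of the hypercubical lattice},
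Quart. J. Math. Oxford \textbf{13} (1962), 108--110.

\bibitem{Hut18} T. Hutchcroft, \emph{The Hammersley--Welsh bound for self-avoiding
walk revisited}, Electron. Commun. Probab. \textbf{23} (2018), arXiv:1708.09460.

\bibitem{Hut19} T. Hutchcroft, \emph{Self-avoiding walk on nonunimodular
transitive graphs}, Ann. Probab. \textbf{47} (2019), 2801--2829.

\bibitem{Law} G. F. Lawler, \emph{A self-avoiding random walk}, Duke Math. J.
\textbf{47} (1980), 655--693.

\bibitem{Lin} C. Lindorfer, \emph{A general bridge theorem for self-avoiding
walks}, Discrete Math. \textbf{343} (2020), arXiv:1902.08493.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on Trees and Networks},
Cambridge University Press, 2016.

\bibitem{MS} N. Madras and G. Slade, \emph{The Self-Avoiding Walk}, Birkh\"auser,
1993.

\bibitem{SXZ} H. Song, K.-N. Xiang, and S.-C.-H. Zhu, \emph{Connective constants
on Cayley graphs}, 2014, arXiv:1410.2591.

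\bibitem{TT} R. Tessera and M. C. H. Tointon, \emph{A finitary structure theorem
for vertex-transitive graphs of polynomial growth}, Combinatorica \textbf{41}
(2021), 263--298, arXiv:1908.06044.

\bibitem{Var} N. Th. Varopoulos, \emph{Isoperimetric inequalities and Markov
chains}, J. Funct. Anal. \textbf{63} (1985), 215--239.

\end{thebibliography}

\end{document}
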